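\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{eg}[thm]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}

\title[Complements and semipositive volume forms]{On log canonical complements for pairs with semipositive volume forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a normal projective variety is of Calabi--Yau type as soon as it carries a measure of finite mass with nonnegative Ricci current. The same holds for pairs. The measure may be arbitrarily singular, and the anti-log canonical divisor need not be nef or $\Q$-Cartier. As an application we obtain $\Q$-complements on plt weak log Fano pairs whose anti-log canonical divisor is hermitian semipositive on the reduced boundary. Examples show that the finiteness of the mass cannot be relaxed to log canonical growth, and that the complement cannot in general be chosen klt.
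\end{abstract}
\maketitle

\section{Introduction}

All varieties are defined over $\C$. A \emph{pair} $(X,\Delta)$ consists of a normal projective variety and an effective $\Q$-divisor. We do not require $K_X+\Delta$ to be $\Q$-Cartier.

\begin{defi}
A \emph{$\Q$-complement} of $(X,\Delta)$ is an effective $\Q$-divisor $D$ such that $K_X+\Delta+D\sim_\Q0$ and $(X,\Delta+D)$ is log canonical. A pair which has one is said to be of \emph{Calabi--Yau type}.
\end{defi}

\begin{defi}
If a measure $\mu$ on a complex manifold is written in local coordinates as $e^{-\psi}|dz_1\wedge\dots\wedge dz_n|^2$ with $\psi\in L^1_{\rm loc}$, we put $\Ric\mu=dd^c\psi$. Here $dd^c\log|z|^2=[z=0]$. A \emph{semipositive volume form} on $(X,\Delta)$ is such a measure on $X_{\rm reg}$ satisfying
\[
\Ric\mu\ge[\Delta]\qquad\text{and}\qquad \mu(X_{\rm reg})<\infty .
\]
\end{defi}

When $X$ is smooth and $\Delta=0$, this is a plurisubharmonic (psh) metric on $-K_X$ with trivial multiplier ideal.

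Gongyo \cite{Go} examined three properties of log canonical pairs with $-(K_X+\Delta)$ nef and big, all of which hold for surfaces by Shokurov \cite{S}. They are the semi-ampleness of $-(K_X+\Delta)$, the existence of a $\Q$-complement, and the polyhedrality of the cone of curves. He showed that each can fail from dimension three on. In his examples the failure is inherited from an lc center, on which the anti-log canonical divisor is nef but no longer big. One is thus led to ask what kind of positivity produces a complement in the absence of both bigness and semi-ampleness. In characteristic $p$ a Frobenius splitting is enough, by Schwede and Smith \cite{SS}. We prove an archimedean counterpart of their theorem.

\begin{thm}[=Theorem \ref{final}]\label{main}
Let $(X,\Delta)$ be a pair with a semipositive volume form. Then $(X,\Delta)$ has a $\Q$-complement.
\end{thm}

In particular, a klt pair has a $\Q$-complement whenever $-(K_X+\Delta)$ has a locally bounded psh metric. For weak log Fano pairs we deduce the following.

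\begin{cor}[=Corollary \ref{plt}]
Let $(X,\Delta)$ be a plt pair with $-(K_X+\Delta)$ nef and big. If the restriction of $-(K_X+\Delta)$ to $\lfloor\Delta\rfloor$ has a locally bounded psh metric, then $(X,\Delta)$ has a $\Q$-complement.
\end{cor}

The closest earlier results concern the existence of some effective anti-canonical divisor, with no control of its singularities. Nonvanishing for nef anti-canonical divisors on threefolds is studied in \cite{LMPTX} and \cite{Mu}. In all dimensions, OpenAI \cite{O1,O2} proved that $\kappa(-K_X)\ge0$ when $X$ is smooth and $-K_X$ has a smooth semipositive metric. Theorem \ref{main} contains this result, and its proof does not use it. The conjecture that varieties of dense globally $F$-split type are of Calabi--Yau type (see \cite{SS}, and \cite{GT} for surfaces) is not settled here.

The proof goes as follows. Put $L=-(K_X+\Delta)$. In Section \ref{sec-mmp} we pass to a model on which $L$ is nef and has a psh metric without Lelong numbers. For this we adapt to $L$ two arguments designed for $K_X+\Delta$: the termination argument of OpenAI and Hacon--Wang \cite{HW}, and the method of extremal sections by which Cao and P\u aun \cite{CP2} treat a theorem of \cite{O3}.

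In Section \ref{sec-dom} we consider the rational functions whose poles are bounded numerically by a multiple of $L$. We show that they form the function field of a variety of Fano type. Hence, if $kL-M$ is pseudo-effective for some $k$, sections of $M+mL$ can be converted into sections of multiples of $L$, with control of the order of vanishing along any given divisor. This refines the conversion theorem of \cite{O2}.

In Section \ref{sec-compl} we first assume that $X$ is rationally connected. If there is no complement, the fixed part of $L$ has a non-trivial multiplier ideal $\J$ at some exponent $c<1$. The injectivity theorem of Gongyo and Matsumura shows that $H^i(\J(mL))\to H^i(\OO(mL))$ is injective for every divisible $m\ge0$. The hard Lefschetz theorem and Section \ref{sec-dom} show that it is surjective for $m\gg0$. Euler characteristics are polynomial in $m$, so the map is bijective for $m=0$ as well. This gives $1\in\J$, which is absurd. The general case follows from the structure theorem of Matsumura and Wang together with a lemma on torus-invariant complements. Section \ref{sec-ex} contains the examples.

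\section{Preliminaries and Lemmas}

We use the terminology of \cite{KM}. A \emph{divisorial valuation} is a positive rational multiple $v$ of the order of vanishing along a prime divisor over $X$. Its log discrepancy is $A_{X,\Delta}(v)$, and $A_X=A_{X,0}$. For a pseudo-effective $\Q$-Cartier divisor $N$ we denote by $\sigma_v(N)$ Nakayama's asymptotic order \cite[Chapter III]{N}. It is lower semicontinuous in $N$. On a fixed smooth model it is positive for only finitely many prime divisors. It is at most the generic Lelong number $v(T)$ of any closed positive current $T$ in the class of $N$.

Metrics are written additively, and $\varphi_D$ is the singular metric defined by a $\Q$-divisor $D$. By Skoda's theorem, a psh metric $\varphi$ has no Lelong numbers if and only if $e^{-k\varphi}$ is locally integrable for all $k$. By H\"older's inequality this property is preserved by finite covers, and adding $k\varphi$ to the metric of a klt boundary leaves the multiplier ideal trivial.

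\begin{nota}\label{nota}
Let $(X,\Delta)$ be klt of dimension $n$ and let $\pi\colon Y\to X$ be a log resolution. We write $L$ for both $-(K_X+\Delta)$ and its pull-back, and set
\[
K_Y+\Gamma=-L,\qquad P=-\lfloor\Gamma\rfloor,\qquad \Sigma=\Supp\{\Gamma\}.
\]
Then $P$ is effective and exceptional, $R\pi_*\OO_Y(P)=\OO_X$, and
\begin{equation}\label{adj}
mL+P=K_Y+\{\Gamma\}+(m+1)L .
\end{equation}
Psh functions on a normal space extend across subsets of codimension two. So the semipositive volume forms on $(X,\Delta)$ are the finite measures $e^{-\varphi-\varphi_\Gamma}$ on $Y$, with $\varphi$ a psh metric on $L$.
\end{nota}

Besides \cite{BCHM} and the strong openness theorem \cite{GZ}, we use the following results.

\begin{thm}[\cite{PT}, \cite{CP1}, {\cite[Theorem 21.1 and \S26]{HPS}}]\label{direct}
Let $f\colon Y\to Z$ be a projective surjective morphism of connected complex manifolds, and let $F$ be a line bundle with a psh metric $\varphi$. Then the fibrewise $L^2$ metric on $\mathcal E=f_*(\OO_Y(K_{Y/Z}+F)\otimes\J(\varphi))$ is semipositively curved. If moreover $Z$ is compact K\"ahler and $c_1(\det\mathcal E)=0$, then $\mathcal E$ is a hermitian flat vector bundle.
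\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{GM}}]\label{inj}
Let $Y$ be smooth and projective. Let $N$ be a line bundle with a psh metric $\varphi_N$, and let $F$ be a line bundle with a metric $\varphi_F=a\varphi_N+\varphi_\Theta$, where $a>0$ and $\Theta\ge0$. If $0\ne s\in H^0(Y,N)$ and $|s|^2e^{-\varphi_N}$ is bounded, then multiplication by $s$ is an injection
\[
H^i(\OO_Y(K_Y+F)\otimes\J(\varphi_F))\to H^i(\OO_Y(K_Y+F+N)\otimes\J(\varphi_F+\varphi_N)).
\]
\end{thm}

\begin{thm}[\cite{DPS}]\label{HL}
Let $Y$ be smooth and projective of dimension $n$, let $h$ be an ample class, and let $F$ be a line bundle with a psh metric whose multiplier ideal is trivial. Then cup product with $h^i$ maps $H^0(\Omega_Y^{n-i}(F))$ onto $H^i(K_Y+F)$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{CaP}}]\label{orb}
Let $(Y,B)$ be a log smooth lc pair with $K_Y+B$ pseudo-effective, and let $\tau$ be a Kawamata cover adapted to $B$. Then every quotient of a tensor power of the orbifold cotangent bundle $\tau^*\Omega^1(Y,B)$ has nonnegative degree on $\tau^*\alpha$, for every movable curve class $\alpha$ on $Y$.
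\end{thm}

\begin{thm}[OpenAI; see {\cite[Theorem 4.1]{HW}}]\label{sector}
Let $(V_j,o_j)$ be algebraic Gorenstein klt germs of a fixed dimension $n\ge2$. Let $\gamma_j$ be an automorphism of finite order of $(V_j,o_j)$ for which the canonical sheaf has a semi-invariant generator. After passing to a subsequence, there are $C>0$, $l\in\Z_{>0}$ and divisorial valuations $w_j$ centered at $o_j$ with the following properties. We have $A_{V_j}(w_j)\le C$, and $w_j(h)\equiv l\alpha \pmod\Z$ for every nonzero rational function $h$ on which $\gamma_j$ acts by $e^{2\pi\sqrt{-1}\alpha}$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{MW}, \cite[Theorems B and I]{GGK}}]\label{structure}
Let $(X,\Delta)$ be klt with $-(K_X+\Delta)$ nef. After a finite quasi-\'etale cover, $(X,\Delta)$ is the flat bundle over $A\times B$ associated with a representation $\rho\colon\pi_1(A\times B)\to\operatorname{Aut}(F,\Delta_F)$. Here $F$ is rationally connected, $A$ is an abelian variety, $B$ is klt with $K_B\sim0$, and every linear representation of $\pi_1(B)$ has finite image.
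\end{thm}

\begin{lem}\label{open}
Let $Y$ be smooth and projective. Let $\mu$ be a finite measure with $\Ric\mu=T+[\Gamma]$, where $T\ge0$ and $\Gamma$ is any $\Q$-divisor.
\begin{itemize}
\item[(i)] For every quasi-psh function $\chi$, the measure $e^{-\varepsilon\chi}\mu$ is finite for $0<\varepsilon\ll1$.
\item[(ii)] There is a rational $\delta>0$ such that $A_{Y,\Gamma}(v)-(1+\delta)v(T)\ge\delta A_Y(v)$ for all divisorial $v$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma_1-E$ with $\Gamma_1\ge0$ and $E\ge0$ integral. Locally the density of $\mu$ is $|s_E|^2e^{-\phi}$, where $\phi$ is a potential of $T+[\Gamma_1]$. By \cite{GZ}, $|s_E|^2e^{-(1+\eta)\phi}$ is integrable for some $\eta>0$. So the density lies in $L^{1+\eta}$, and (i) follows from H\"older's inequality. The integrability also gives $A_Y(v)+v(E)\ge(1+\eta)(v(T)+v(\Gamma_1))$. Hence the left side of (ii) is at least $(1-\frac{1+\delta}{1+\eta})A_Y(v)$ for $\delta<\eta$.
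\end{proof}

\begin{lem}\label{approx}
Let $Y$ be smooth and projective, and let $\Gamma,N,H$ be $\Q$-divisors with $N$ pseudo-effective and $H$ nef and big. Suppose that $A_{Y,\Gamma}(v)-\sigma_v(N)\ge\delta A_Y(v)$ for some $\delta>0$ and all divisorial $v$. Then $(Y,\Gamma+G)$ is sub-klt for some effective $G\sim_\Q N+H$.
\end{lem}

\begin{proof}
Write $H\sim_\Q2H_1+E$ with $H_1$ ample and $E\ge0$ so small that $v(E)<\delta A_Y(v)$ for all $v$. The ideal $\mathfrak a=\J(\|m(N+H_1)\|)$ satisfies $v(\mathfrak a)\le m\sigma_v(N)$. For large divisible $m$ the sheaf $\mathfrak a\otimes\OO_Y(m(N+2H_1))$ is globally generated \cite[Chapter 11]{L}. Take $G=E+\frac1m\dv(s)$ for a general section $s$.
\end{proof}

\begin{lem}\label{qfact}
If $(X,\Delta)$ has a semipositive volume form $\mu$, then it has a small $\Q$-factorialization, and this is a klt pair.
\end{lem}

\begin{proof}
Let $\pi\colon Y\to X$ be a resolution. For a nonzero local section $\eta$ of $\OO_X(K_X)$, the function $\log(|\eta|^2/\mu)$ is psh on $X_{\rm reg}$, so it extends to $X$. Thus, locally over $X$, the current $\Ric\mu$ on $Y$ is bounded below by a divisor. By Siu's decomposition, $\Ric\mu=T+[\Gamma]$ with $T\ge0$ and $\pi_*\Gamma=\Delta$. Let $H$ be ample on $X$. Lemmas \ref{open} and \ref{approx} give a sub-klt pair $(Y,\Gamma+G)$ with $G\ge0$ and $K_Y+\Gamma+G\sim_\Q\pi^*H$. Hence $(X,\Delta+\pi_*G)$ is klt, and we apply \cite[Corollary 1.4.3]{BCHM}.
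\end{proof}

\begin{lem}\label{push}
Let $f\colon Y\to Z$ be a surjective morphism of smooth projective varieties. Let $\mu$ be a finite measure with $\Ric\mu\ge f^*\omega-[E]$, where $\omega$ is a K\"ahler form and $E\ge0$ is integral. Suppose that $f_*\OO_Y(E)$ has rank one. Then $\Ric f_*\mu\ge\omega-[E_Z]$ for a divisor $E_Z\ge0$ such that every prime divisor dominating a component of $E_Z$ lies in $\Supp E$.
\end{lem}

\begin{proof}
Let $\OO_Z(E_Z)\subset\C(Z)$ be the reflexive hull of $f_*\OO_Y(E)$. This $E_Z$ has the last property. Work over a coordinate ball on which $\omega=dd^cg$, and write $\mu=e^{-\psi}$. Apply Theorem \ref{direct} to $F=E-K_Y$ with the psh metric $\psi+\varphi_E-f^*g$. The direct image $\mathcal E\subset f_*\OO_Y(E)$ contains the section $1$, because $\mu$ is finite. The squared norm of this section is $e^g$ times the density of $f_*\mu$. Its zero divisor in $\mathcal E^{**}$ is at most $E_Z$. The assertion follows.
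\end{proof}

\section{On the anti-log canonical minimal model}\label{sec-mmp}

The proof of the next theorem follows \cite{HW}, with Lemma \ref{open} supplying the lower bound on log discrepancies. The existence of the steps of the program is also shown in \cite{CJKL}.

\begin{thm}\label{mmp}
Let $(X,\Delta)$ be a $\Q$-factorial pair with a semipositive volume form. Then some $L$-MMP terminates with a model on which $L$ is nef.
\end{thm}

\begin{proof}
We use Notation \ref{nota} and take $\delta$ from Lemma \ref{open}. Fix an ample divisor $H$ with $L+H$ ample. For rational $t>0$, Lemma \ref{approx} gives a klt pair $(X,\Delta+G_t)$ with $G_t$ big and $K_X+\Delta+G_t\sim_\Q\delta(L+tH)$. So by \cite{BCHM} we can run an $L$-MMP $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ with scaling of $H$. Suppose that it is infinite. Then the nef thresholds $\lambda_i$ tend to $0$, again by \cite{BCHM}.

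Let $L_i$, $\Delta_i$ be the transforms on $X_i$, and put $e_i(v)=v(L)-v(L_i)$. This is nondecreasing in $i$, and
\begin{gather*}
\sigma_v(L+\lambda_iH)=\sum_{j<i}\Bigl(1-\frac{\lambda_i}{\lambda_j}\Bigr)\bigl(e_{j+1}(v)-e_j(v)\bigr)\le e_i(v),\\
e_i(v)=\sigma_v(L)-\sigma_v(L_i).
\end{gather*}
In particular
\begin{equation}\label{lower}
A_{X_i,\Delta_i}(v)=A_{X,\Delta}(v)-e_i(v)\ge\delta A_Y(v).
\end{equation}
Fix $s\in\Z_{>0}$. The ideals $\J(\|s\pi^*(L+tH)\|)$ decrease as $t\downarrow0$. They become globally generated after a twist independent of $t\le1$, so they stabilize to an ideal $\mathcal I_s$. The usual bounds for multiplier ideals give, for $i\ge i(s)$ and all $v$,
\begin{equation}\label{unif}
\sigma_v(L)-\tfrac1sA_Y(v)\le\tfrac1sv(\mathcal I_s)\le e_i(v)\le\sigma_v(L).
\end{equation}

\begin{cl}\label{count}
Only countably many numbers are of the form $e=\lim_j\sigma_{v_j}(L)$, where the $v_j$ are $\Z$-valued divisorial valuations and $A_Y(v_j)$ is bounded.
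\end{cl}

\begin{proof}[Proof of Claim \ref{count}]
Fix a tower of smooth models $\cdots\to Y_2\to Y_1\to Y$ such that $\mathcal I_s$ is invertible on $Y_s$. The numbers $A_{Y_s}(v_j)$ are bounded positive integers, nonincreasing in $s$. After passing to a diagonal subsequence, there is an $s_0$ such that for each $s\ge s_0$ we have $v_j(K_{Y_s/Y_{s_0}})=0$ for $j\gg0$. The center of $v_j$ is then not contained in the exceptional locus of $Y_s\to Y_{s_0}$. Therefore
\[
v_j(\mathcal I_s)=\sum_Q v_j(Q)\ord_Q(\mathcal I_s),
\]
where $Q$ runs over the finitely many prime divisors on $Y_{s_0}$ with $\sigma_Q(L)>0$. The integers $v_j(Q)$ are bounded, since each $Q$ has positive log canonical threshold. We may assume that they are constants $c_Q$. Letting $j$ and then $s$ tend to infinity in \eqref{unif}, we get $e=\sum c_Q\sigma_Q(L)$.
\end{proof}

\begin{cl}\label{index}
There is an integer $r>0$ such that $rL_i$ is Cartier for all $i$.
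\end{cl}

\begin{proof}[Proof of Claim \ref{index}]
Let $dL$ be Cartier. Suppose that $dL_{i_j}$ has index $r_j\to\infty$ at a point $x_j$. Then $i_j\to\infty$. Let $(V_j,o_j)$ be the abelian quasi-\'etale cover defined by the subgroup of the local class group generated by $K_{X_{i_j}}$ and $dL_{i_j}$. It is Gorenstein and klt, and $o_j$ is the only point over $x_j$. The pull-back of $dL_{i_j}$ is the divisor of a semi-invariant function $h_j$ whose character has order $r_j$.

Let $\alpha$ be any real number. Choose $\gamma_j$ in the Galois group acting on $h_j$ by $e^{2\pi\sqrt{-1}\alpha_j}$ with $\alpha_j\to\alpha$. Take $w_j$, $C$, $l$ from Theorem \ref{sector}. The restriction $v_j$ of $w_j$ to $\C(X)$ is $\Z$-valued, and $A_Y(v_j)\le C/\delta$ by \eqref{lower}. Hence $\sigma_{v_j}(L)$ is bounded, and we may assume that it converges to some $e$. By \eqref{unif}, $e_{i_j}(v_j)\to e$ as well. On the other hand
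\[
d\,e_{i_j}(v_j)=v_j(dL)-w_j(h_j)\equiv-l\alpha_j\pmod\Z .
\]
Thus $de\equiv-l\alpha$. By Claim \ref{count} this is possible for only countably many $\alpha$, a contradiction.
\end{proof}

Put $k=2nr+2$ and choose $s\ge2k/\delta$. For $i\ge i(s)$, \eqref{lower} and \eqref{unif} give $\sigma_v(kL_i)\le\frac12A_{X_i,\Delta_i}(v)$. Let $H'$ be an ample divisor on $X_i$. By Lemma \ref{approx}, for each rational $\eta>0$ the divisor $(k-1)L_i+\eta H'$ is $\Q$-linearly equivalent to a klt log canonical divisor. Let $C$ be a curve of minimal $H'$-degree in the ray contracted at the $i$-th step. Kawamata's bound on the length of extremal rays \cite{K} gives $-((k-1)L_i+\eta H')\cdot C\le2n$. As $\eta\to0$ this contradicts $L_i\cdot C\le-1/r$.
\end{proof}

For nef klt log canonical divisors, the analogue of the next theorem is proved in \cite{O3}. We use extremal sections, as in \cite[Theorem 3.1]{CP2}, together with a convexity argument in the style of Berndtsson and Lempert \cite{BL}.

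\begin{thm}\label{lelong}
Let $(X,\Delta)$ be a klt pair with a semipositive volume form, and suppose that $L$ is nef. Then on any log resolution $Y$, the psh metric $\varphi$ on $L$ with minimal singularities has no Lelong numbers.
\end{thm}

\begin{proof}
The measure $\mu=e^{-\varphi-\varphi_\Gamma}$ is finite. Fix a smooth metric $\varphi_0$ on $L$. By Lemma \ref{open}, choose $0<\delta<1$ such that $e^{\delta(\varphi_0-\varphi)}\mu$ is finite. Suppose that $\varphi\le\nu\log|z|^2+O(1)$ near a point $y$, with $\nu>0$.

Let $m$ range over the multiples of the Cartier index of $L$. By Fujita vanishing there is an ample divisor $H$ on $X$ such that every $mL+H$ is globally generated. Give its pull-back a smooth semipositive metric $\varphi_H$. For $\sigma\in H^0(Y,mL+H)$ put
\[
u_\sigma=\tfrac1m(\log|\sigma|^2-\varphi_H)-\varphi,\qquad I(\sigma)=\int e^{\delta u_\sigma}\,d\mu .
\]
Choose $s=s_m$ maximizing $|s(y)|$ subject to $I(s)=1$. Then $s(y)\ne0$. Write $u=u_m=u_s$.

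Let $b_m=\sup(\varphi+u_m-\varphi_0)$. Along a subsequence, $\varphi+u_m-b_m$ converges almost everywhere to a psh metric on $L$. Since $e^{\delta(u_m-b_m)}\le e^{\delta(\varphi_0-\varphi)}$, dominated convergence shows that $b_m$ has a finite limit. By the minimality of $\varphi$ we get
\begin{equation}\label{limit}
u_m\to u_\infty\le C\ \text{ almost everywhere},
\end{equation}
and the functions $e^{\delta u_m}$ have a common integrable bound.

Put $\lambda=(n+\operatorname{mult}_yP)/\nu$ and $c=\lambda+1$, and let $m>c+1$. For real $t$ set
\[
\|\sigma\|_t^2=\int\Bigl|\frac\sigma s\Bigr|^2e^{\delta u-c\max(t-u,0)}\,d\mu,\qquad
k_m(t)=-\log\min_{\sigma(y)=s(y)}\|\sigma\|_t^2 .
\]
By \eqref{adj}, this is the $L^2$ norm on $H^0(mL+H+P)=H^0(mL+H)$ for the metric
\[
\varphi_{\{\Gamma\}}+\varphi_H+(1+\delta)\varphi+(m-\delta-c)(\varphi+u)+c\max(\varphi+t,\varphi+u).
\]
With $t=\operatorname{Re}\tau$ this metric is psh on $Y\times\C$, because $\varphi+u+\frac1m\varphi_H=\frac1m\log|s|^2$. So $k_m$ is convex by Theorem \ref{direct}.

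For fixed $m$ and large $t$, we have $u\ge t$ on a ball $|z|^2\le c_me^{-t/\nu}$. There the density of $\mu$ is at least a constant times $|s_P|^2$, and $s_P$ is a monomial in suitable coordinates. Integrating over this ball gives $k_m(t)\le\lambda t+O(1)$. Hence the slopes of $k_m$ are at most $\lambda$, and for $t\ge0$
\[
k_m(0)\ge k_m(t)-\lambda t\ge-\log\|s\|_t^2-\lambda t .
\]
By \eqref{limit}, $\limsup_m\|s\|_t^2\le e^{-c(t-C)}$. Thus $\liminf k_m(0)\ge t-cC$ for all $t\ge0$. So there are sections $\sigma=\sigma_m$ with $\sigma(y)=s(y)$ and $\|\sigma\|_0\to0$.

Put $\theta=\delta/m$ and $w=e^{-c\max(-u,0)}$. The measure $e^{\delta u}\mu$ has mass one, and the integral of $w^{-\delta/c}$ against it is at most $b=1+\mu(Y)$. For $m\gg0$ we have $\theta/(1-\theta)\le\delta/c$, and H\"older's inequality gives
\[
I(\sigma)=\int\Bigl(\Bigl|\frac\sigma s\Bigr|^2w\Bigr)^{\theta}w^{-\theta}e^{\delta u}\,d\mu\le\bigl(\|\sigma\|_0^2\,b^{c/\delta}\bigr)^\theta<1 .
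\]
A multiple of $\sigma$ now contradicts the choice of $s$.
\end{proof}

\section{On divisors dominated by the anti-log canonical divisor}\label{sec-dom}

In this section $(X,\Delta)$ is a $\Q$-factorial pair with a semipositive volume form $\mu$. We call a $\Q$-divisor $M$ on $X$ \emph{dominated} if $kL-M$ is pseudo-effective for some $k>0$. An effective divisor is dominated if and only if all its components are.

Let $K_0\subset\C(X)$ be the set of functions whose polar divisor is dominated. It is a subfield, since the zeros and the poles of a function are linearly equivalent. It is algebraically closed in $\C(X)$, since a root of a monic polynomial has poles only where some coefficient has one. We call a prime divisor $Q\subset X$ \emph{vertical} if $\ord_Q$ is nontrivial on $K_0$, and \emph{horizontal} otherwise. A vertical divisor is a pole of an element of $K_0$, so it is dominated.

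\begin{thm}\label{base}
The field $K_0$ is the function field of a $\Q$-factorial variety $Z$ of Fano type whose prime divisors correspond exactly to the restrictions of the valuations $\ord_Q$, with $Q\subset X$ vertical.
\end{thm}

\begin{proof}
We may assume $K_0\ne\C$. The restrictions in question are divisorial; call the corresponding divisors \emph{visible}. On any projective model of $K_0$, all but finitely many prime divisors are visible, and all but finitely many visible divisors appear. Choose a smooth model $Z_0$ on which all of them appear, and a log resolution $\pi\colon Y\to X$ with a morphism $f\colon Y\to Z_0$.

Let $H$ be very ample on $Z_0$, with a smooth metric $\varphi_H$ of curvature $\omega>0$. The divisor $\pi_*f^*H$ is dominated. So $kL-f^*H+E_1$ has a psh metric $\varphi_1$ for some $k>0$ and some $\pi$-exceptional $E_1\ge0$. Write $\mu=e^{-\varphi-\varphi_\Gamma}$, and replace $\varphi$ by
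\[
(1-k\varepsilon)\varphi+\varepsilon(\varphi_1+f^*\varphi_H-\varphi_{E_1}).
\]
For small rational $\varepsilon>0$, the resulting measure $\mu'$ is finite by Lemma \ref{open}. It satisfies $\Ric\mu'\ge\varepsilon f^*\omega-[E]$ for some integral $\pi$-exceptional $E\ge0$.

A rational section of $f_*\OO_Y(E)$ is a function whose poles on $X$ are vertical, so it lies in $K_0$. Thus $f_*\OO_Y(E)$ has rank one. By Lemma \ref{push}, $\Ric f_*\mu'\ge\varepsilon\omega-[E_Z]$, where no component of $E_Z$ is visible. Apply Lemmas \ref{open} and \ref{approx} on $Z_0$ with $N=-K_{Z_0}+E_Z-\varepsilon H$. We obtain a big divisor $G\ge0$ such that $(Z_0,G-E_Z)$ is sub-klt and $K_{Z_0}+G-E_Z\sim_\Q0$.

Pull this sub-pair back crepantly to a sufficiently high log resolution $Z_1$. Negative coefficients occur only on invisible divisors. Raise the coefficient of every invisible divisor to a number just below $1$. We get a klt pair $(Z_1,B)$ with $B$ big and $K_{Z_1}+B\sim_\Q E_2$, where $E_2\ge0$ is supported exactly on the invisible divisors. A function on $Z_1$ with poles only along $E_2$ has no poles on $X$. Hence $\kappa(E_2)=0$.

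By \cite{BCHM}, a $(K_{Z_1}+B)$-MMP ends with a good minimal model $Z$. It contracts exactly the components of $E_2$. The boundary $B_Z$ is big and klt, and $K_Z+B_Z\sim_\Q0$. So $Z$ is of Fano type.
\end{proof}

For a vertical $Q$ write $\ord_Q|_{K_0}=e_Q\ord_{\bar Q}$. For a $\Q$-divisor $N$ on $X$, let $N_Z$ be the $\Q$-divisor on $Z$ whose coefficient at $R$ is $\min_{\bar Q=R}\ord_Q(N)/e_Q$. If the horizontal part of $N$ is effective, then for $h\in K_0^*\otimes\Q$
\begin{equation}\label{transfer}
\dv_X(h)+N\ge0\iff\dv_Z(h)+N_Z\ge0 .
\end{equation}
Recall that $Z$ is a Mori dream space \cite[Corollary 1.3.2]{BCHM}.

\begin{cor}\label{fg}
If $\kappa(L)\ge0$, then $\bigoplus_{k\ge0} H^0(X,kdL)$ is generated in degree one for some $d>0$.
\end{cor}

\begin{proof}
Let $L\sim_\Q N\ge0$. Every section of a multiple of $N$ lies in $K_0$. By \eqref{transfer}, the section ring of $N$ is that of $N_Z$, which is finitely generated.
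\end{proof}

\begin{cor}\label{convert}
Let $M$ be dominated, and let $G_j\sim_\Q M+m_jL$ be effective, where $0<m_1<m_2<\cdots$ are integers. Then $L\sim_\Q D$ for some $D\ge0$. If $v$ is a divisorial valuation with $v(G_j)$ bounded, then $D$ can be chosen with $v(D)=0$.
\end{cor}

\begin{proof}
We treat both assertions together by allowing $v$ to be trivial. Put $N=(G_2-G_1)/(m_2-m_1)\sim_\Q L$ and $\varepsilon_j=1/(m_j-m_1)$. There are $h_j\in\C(X)^*\otimes\Q$ with
\[
\dv(h_j)+N+\varepsilon_jG_1=\varepsilon_jG_j\ge0 .
\]
The poles of $h_j$ lie in the dominated divisor $G_1+G_2$, so $h_j\in K_0^*\otimes\Q$. Letting $j\to\infty$, we see that the horizontal part of $N$ is effective and that $v(h_j)\to-v(N)$.

For a fixed sufficiently large divisor $G$ on $Z$ we have $\dv_Z(h_j)+N_Z+\varepsilon_jG\ge0$. Hence $N_Z$ is pseudo-effective. The valuation $w=v|_{K_0}$ is trivial or divisorial, and lower semicontinuity gives $\sigma_w(N_Z)\le w(N_Z)-v(N)$. On a Mori dream space, $\sigma_w(N_Z)$ is attained by an effective divisor $\dv_Z(h)+N_Z$. Then $D=\dv_X(h)+N$ is effective by \eqref{transfer}, and $v(D)=w(h)+v(N)\le0$.
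\end{proof}

We apply this to twisted polyvector fields. The use of determinants below goes back to \cite{DPS} and \cite{LP}.

\begin{prop}\label{tensor}
Suppose in addition that $L$ is nef, and use Notation \ref{nota}. Let $dL$ be Cartier on $X$ and fix $i\ge0$. Suppose that for infinitely many positive multiples $m$ of $d$ we are given
\[
0\ne u_m\in H^0\bigl(Y,\textstyle\bigwedge^iT_Y(-\log\Sigma)\otimes\OO_Y(mL+P)\bigr).
\]
Then $\kappa(L)\ge0$. If $\ord_Q(u_m)$ is bounded for a prime divisor $Q\subset Y$, then $Q\not\subset\Supp\pi^*D$ for some effective $D\sim_\Q L$.
\end{prop}

\begin{proof}
Let $\mathcal V\subset\bigwedge^iT_Y(-\log\Sigma)$ be the saturated subsheaf generically spanned by the $u_m$. Let $r$ be its rank and put $\OO_Y(M)=\det\mathcal V$. Then $\OO_Y(M)$ embeds in $T_Y(-\log\Sigma)^{\otimes ri}$.

We first show that $\pi_*M$ is dominated. Let $H$ be an ample $\Q$-divisor on $X$ and let $G\sim_\Q L+H$ be general with small coefficients. Let $E$ be the reduced exceptional divisor of $\pi$, and put $B=\pi_*^{-1}\Delta+\pi^*G+E$. Then $(Y,B)$ is log smooth and lc, and $K_Y+B$ is pseudo-effective. Along a component $\{z=0\}$ of coefficient $b$, the normal generator of the orbifold tangent bundle is $z^b\partial_z$. Since $\Sigma$ contains $\pi_*^{-1}\Delta$, this bundle contains $\tau^*T_Y(-\log\Sigma)\otimes\OO(-\tau^*(\pi^*G+E))$. Dualizing, we get a nonzero map
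\[
\tau^*\Omega^1(Y,B)^{\otimes ri}\to\OO\bigl(\tau^*(ri(\pi^*G+E)-M)\bigr).
\]
By Theorem \ref{orb} and \cite{BDPP}, $ri(\pi^*G+E)-M$ is pseudo-effective. Pushing forward and letting $H\to0$, we see that $riL-\pi_*M$ is pseudo-effective.

Choose $u_{m_1},\dots,u_{m_r}$ forming a generic basis of $\mathcal V$. Write $u_m=\sum_jg_{m,j}u_{m_j}$, where $g_{m,j}$ is a rational section of $(m-m_j)L$. Choose $j$ with $g_{m,j}\ne0$. In the second assertion we can choose it so that $\ord_Q(g_{m,j})\le\ord_Q(u_m)$. Replacing $u_{m_j}$ by $u_m$ in the wedge product shows that $g_{m,j}\,u_{m_1}\wedge\dots\wedge u_{m_r}$ is a regular section of $M+rP+k_mL$, with $k_m\to\infty$. Its divisor $G'_m$ has bounded coefficient at $Q$. The difference $\pi^*\pi_*G'_m-G'_m$ does not depend on $m$. So Corollary \ref{convert} applies to $\pi_*G'_m\sim\pi_*M+k_mL$.
\end{proof}

\section{On the existence of complements}\label{sec-compl}

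\begin{lem}\label{logHL}
In Notation \ref{nota}, suppose that $L$ has a psh metric on $Y$ without Lelong numbers. Let $h$ be an ample class and let $mL$ be Cartier, $m\ge0$. Then contraction with $h^i\in H^i(\Omega_Y^i)$ is a surjection
\[
H^0\bigl(\textstyle\bigwedge^iT_Y(-\log\Sigma)\otimes\OO_Y(mL+P)\bigr)\to H^i(Y,mL+P).
\]
\end{lem}

\begin{proof}
Put $N=(m+1)L$, so that $K_Y+\lceil N\rceil=mL+P$. Take a Kawamata cover $\tau\colon Y'\to Y$ with Galois group $G$ such that $\tau^*N$ is integral. A computation at the generic points of the branch divisor gives
\[
\bigl(\tau_*\Omega^j_{Y'}(\tau^*N)\bigr)^G=\Omega^j_Y(\log\Sigma)(\lfloor N\rfloor)=\textstyle\bigwedge^{n-j}T_Y(-\log\Sigma)\otimes\OO_Y(mL+P).
\]
Apply Theorem \ref{HL} to $\tau^*N$ and $\tau^*h$, and take $G$-invariants.
\end{proof}

\begin{thm}\label{rc}
Let $(X,\Delta)$ be a klt pair with a semipositive volume form. Suppose that $L$ is nef and that $H^i(X,\OO_X)=0$ for $i>0$. Then $(X,\Delta)$ has a $\Q$-complement.
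\end{thm}

\begin{proof}
We may assume that $X$ is $\Q$-factorial. By Theorem \ref{lelong}, Lemma \ref{logHL} applies on every log resolution. For divisible $m$, the function $\chi(Y,mL+P)$ is a polynomial with value $1$ at $m=0$. So for some $i$ we have $H^i(Y,mL+P)\ne0$ for infinitely many $m>0$. Lemma \ref{logHL} and Proposition \ref{tensor} give $\kappa(L)\ge0$.

Take $d\ge2$ as in Corollary \ref{fg}, with $dL$ Cartier. Choose $Y$ to be also a log resolution of $|dL|$, and let $dF$ be the fixed part on $Y$. Then the pull-back of every effective divisor $\Q$-linearly equivalent to $L$ contains $F$. Let $s\in H^0(X,dL)$ be general and $D=\frac1d\dv(s)$. We have $\pi^*D=F+\frac1dD_1$, where $D_1$ is smooth, possibly empty, and transversal to the strata of $\Supp\Gamma\cup\Supp F$. If the coefficients of $\Gamma+F$ are at most $1$, then $D$ is a $\Q$-complement.

Suppose otherwise. Choose a rational number $0<c<1$ such that $\Gamma+cF$ has a coefficient $\ge1$, and put
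\[
P_c=-\lfloor\Gamma+c\pi^*D\rfloor=-\lfloor\Gamma+cF\rfloor .
\]
Then $P_c$ is not effective, and $0\le P-P_c\le dF$. For $m\ge0$ divisible by $d$, consider the natural maps
\[
\iota^i_m\colon H^i(Y,mL+P_c)\to H^i(Y,mL+P).
\]

\begin{cl}\label{clinj}
The map $\iota_m^i$ is injective for all $i$ and all $m\ge0$.
\end{cl}

\begin{proof}[Proof of Claim \ref{clinj}]
We have
\[
mL+P_c-K_Y\sim_\Q(m+1-c)L+\{\Gamma+c\pi^*D\},\qquad m+1-c>0 .
\]
Let $\varphi$ be the minimal metric on $L$. Then $|s|^2e^{-d\varphi}$ is bounded. Apply Theorem \ref{inj} with $N=dL$. Both multiplier ideals are trivial by Theorem \ref{lelong}. So multiplication by $s$ is injective on $H^i(mL+P_c)$. It factors through $\iota^i_m$, because $P-P_c\le\dv(\pi^*s)$.
\end{proof}

\begin{cl}\label{clsur}
The map $\iota_m^i$ is surjective for all $i$ and all $m\gg0$.
\end{cl}

\begin{proof}[Proof of Claim \ref{clsur}]
Let $Q$ be a component of $F$. By Proposition \ref{tensor}, the sections of $\bigwedge^iT_Y(-\log\Sigma)\otimes\OO_Y(mL+P)$ vanish along $Q$ to an order which tends to infinity with $m$. Hence for $m\gg0$ they are all sections of $\bigwedge^iT_Y\otimes\OO_Y(mL+P_c)$. Their contractions with $h^i$ therefore lie in the image of $\iota^i_m$. We conclude by Lemma \ref{logHL}.
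\end{proof}

The polynomials $\chi(mL+P_c)$ and $\chi(mL+P)$ thus agree for $m\gg0$, and hence for $m=0$. Now $H^i(Y,P)=H^i(X,\OO_X)=0$ for $i>0$. Claim \ref{clinj} with $m=0$ gives $H^i(Y,P_c)=0$ for $i>0$. Therefore $h^0(P_c)=\chi(P_c)=\chi(P)=1$. But $H^0(Y,P)$ consists of the constants, and $P_c\le P$ is not effective, so $H^0(Y,P_c)=0$. This is a contradiction.
\end{proof}

To pass to the general case we need invariant complements. Invariant sections, with no condition on their singularities, play the same role in \cite{Mu} and \cite{O2}.

\begin{lem}\label{torus}
Let $(F,\Delta_F)$ be a klt pair with a $\Q$-complement, and let $T\subset\operatorname{Aut}(F,\Delta_F)$ be an algebraic torus. Then some $\Q$-complement is defined by a section of $-m(K_F+\Delta_F)$ which is invariant for the natural action of $T$.
\end{lem}

\begin{proof}
For a nonzero section $\sigma$ of $-m(K_F+\Delta_F)$, let $a_\sigma(v)$ be the log discrepancy of $(F,\Delta_F+\frac1m\dv\sigma)$. Let $\sigma$ define a complement, and let $\sigma=\sum\sigma_\chi$ be its decomposition into nonzero weight vectors.

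Let $v$ be a $T$-invariant valuation, trivial or divisorial, and let $\xi$ be a rational cocharacter. The twist $v_\xi$ is the invariant valuation with $v_\xi(g)=v(g)+\langle\chi,\xi\rangle$ for functions $g$ of weight $\chi$. The variety $F$ is equivariantly birational to a product $T\times F_0$. For a suitable smooth $F_0$, all the $v_\xi$ are monomial in the coordinates of $T$ and at most one smooth divisor of $F_0$. So $v_\xi$ is trivial or divisorial, and its log discrepancy with respect to a $T$-invariant rational pluricanonical form does not depend on $\xi$. It follows that
\[
0\le a_\sigma(v_\xi)\le\max_\chi a_{\sigma_\chi}(v_\xi)=\max_\chi\bigl(a_{\sigma_\chi}(v)-\tfrac1m\langle\chi,\xi\rangle\bigr)\quad\text{for all }\xi .
\]
By linear programming duality, the rational polytope
\[
\Pi=\{(c_\chi)\mid c_\chi\ge0,\ \textstyle\sum c_\chi=1,\ \sum c_\chi\chi=0\}
\]
has a vertex with $\sum c_\chi a_{\sigma_\chi}(v)\ge0$.

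The polytope $\Pi$ does not depend on $v$. Let $k$ clear the denominators of its vertices. The corresponding sections $\prod\sigma_\chi^{kc_\chi}$ are invariant. Their base ideal $\mathfrak b$ satisfies $v(\mathfrak b)\le kmA_{F,\Delta_F}(v)$ for every invariant divisorial $v$. By equivariant resolution and Bertini's theorem, a general linear combination of them defines a $\Q$-complement.
\end{proof}

\begin{thm}\label{final}
Let $(X,\Delta)$ be a pair with a semipositive volume form. Then $(X,\Delta)$ has a $\Q$-complement.
\end{thm}

\begin{proof}
By Lemma \ref{qfact} we may assume that $X$ is $\Q$-factorial. Let $X\dashrightarrow X'$ be given by Theorem \ref{mmp}. Since this is a birational contraction, the same measure is a semipositive volume form on $(X',\Delta')$. On a common resolution we have $p^*L=q^*L'+E$ with $E\ge0$. So a complement $D'$ on $X'$ yields the complement $p_*(q^*D'+E)$ on $X$. Hence we may assume that $(X,\Delta)$ is klt and $L$ is nef.

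The volume form pulls back to finite quasi-\'etale covers. A complement descends from such a cover: pass to the Galois closure and average over the group. We may therefore assume that $(X,\Delta)$ is as in Theorem \ref{structure}. The image of $\rho$ preserves an ample class on $F$, and $H^1(F,\OO_F)=0$. So the image lies in a linear algebraic group. After an \'etale cover, $\rho$ is trivial on $\pi_1(B)$ and the Zariski closure of its image is connected. This closure is commutative, so it is $T\times U$ with $T$ a torus and $U$ a vector group.

Now $X$ is the product of $B$ with a flat bundle over $A$. By Fubini's theorem this bundle and its fibre $(F,\Delta_F)$ have semipositive volume forms. So we may assume that $B$ is a point, and
\[
X=(\C^q\times F)/\Lambda\xrightarrow{\ \alpha\ }A=\C^q/\Lambda,\qquad \rho(\gamma)=t(\gamma)\exp N(\gamma).
\]
Here $t(\gamma)\in T$ and $N\colon\C^q\to\operatorname{Lie}U$ is real linear. Let $N'$ be the complex linear part of $N$. After the change of coordinates $(z,y)\mapsto(z,\exp(-N'(z))y)$, we may assume that $N$ is antilinear.

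By Theorem \ref{rc} and Lemma \ref{torus}, a complement of $(F,\Delta_F)$ is defined by some $\sigma\in V^T$, where $V=H^0(F,mL|_F)$ and $mL$ is Cartier. It is enough to show that $\rho(\Lambda)$ fixes $\sigma$. Indeed, $\sigma$ then defines a section of $mL$ on $X$. The resulting pair is analytically locally a product over $A$, so it is log canonical.

The sheaf $\mathcal E=\alpha_*\OO_X(mL)$ is the flat bundle associated with $V$. In particular $c_1(\det\mathcal E)=0$. By \eqref{adj} and Theorem \ref{lelong}, it is a direct image of the type considered in Theorem \ref{direct}. So it is hermitian flat, that is, a direct sum of numerically trivial line bundles. Its direct summand $\mathcal U$ associated with $V^T$ is an iterated extension of trivial bundles. By the Krull--Schmidt theorem, $\mathcal U$ is trivial.

Hence there is a holomorphic map $f\colon\C^q\to V^T$ with $f(0)=\sigma$ and $f(z+\gamma)=e^{N(\gamma)}f(z)$ for $\gamma\in\Lambda$. It has polynomial growth, so it is a polynomial. The real polynomial maps $f(z)$ and $e^{N(z)}\sigma$ agree on $\Lambda$, and therefore everywhere. The first is holomorphic and the second is antiholomorphic, so both are constant. Thus $\rho(\Lambda)$ fixes $\sigma$.
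\end{proof}

\begin{cor}\label{plt}
Let $(X,\Delta)$ be a plt pair with $L=-(K_X+\Delta)$ nef and big. Put $S=\lfloor\Delta\rfloor$ and $K_S+\Delta_S=(K_X+\Delta)|_S$. Suppose that $(S,\Delta_S)$ has a semipositive volume form, as is the case when $L|_S$ has a locally bounded psh metric. Then $(X,\Delta)$ has a $\Q$-complement.
\end{cor}

\begin{proof}
If $S=0$, then $L$ is semi-ample. Otherwise $S$ is normal and, by the Koll\'ar--Shokurov connectedness theorem, irreducible. Theorem \ref{final} gives a complement $D_S$ of the klt pair $(S,\Delta_S)$. By Nadel vanishing, $H^1(X,\OO_X(mL-S))=0$ for divisible $m>0$. So $D_S=D|_S$ for an effective $D\sim_\Q L$. By inversion of adjunction \cite{Ka}, $(X,\Delta+D)$ is lc near $S$. Suppose that it is not lc everywhere. Then for $c<1$ close to $1$, the pair $(X,\Delta+cD)$ is plt near $S$ and has a non-klt center disjoint from $S$. Since $(1-c)L$ is nef and big, this contradicts the connectedness theorem.
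\end{proof}

\section{Examples}\label{sec-ex}

\begin{eg}
The complement in Theorem \ref{main} cannot in general be chosen klt. Let $N$ be a non-torsion line bundle of degree zero on an elliptic curve $C$, and let $X=\mathbb P(\OO_C\oplus N)$. This is a unitary flat $\mathbb P^1$-bundle. The flat metric on $C$ and the Fubini--Study metric give a smooth semipositive volume form. But $H^0(X,-mK_X)=\bigoplus_{|j|\le m}H^0(C,N^j)$ is one-dimensional. So the only complement is the sum of the two disjoint sections.
\end{eg}

\begin{eg}\label{atiyah}
The mass must be finite. Let $S$ be the ruled surface given by the non-split extension of $\OO_C$ by $\OO_C$. It has a rational $2$-form $\eta$ with a double pole along a section $C_0$ and no zeros. The measure $|\eta|^2$ has Ricci current $2[C_0]\ge0$ and infinite mass. Although $-K_S$ is nef, $S$ has no $\Q$-complement \cite[1.1]{S}.
\end{eg}

\begin{eg}
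Finiteness of the mass cannot be weakened to log canonical growth. Let $(X,E)$ be the blow-up at the vertex of a projective cone over the surface of Example \ref{atiyah}, with $E$ the exceptional divisor. By \cite[Example 5.5]{Go}, this is a log smooth plt weak log Fano pair without a $\Q$-complement. The nef and big divisor $-(K_X+E)$ has a psh metric $\varphi$ without Lelong numbers. Put $\psi=\varphi+\varphi_E$. Then $dd^c\psi\ge[E]$, and $e^{-c\psi}$ is locally integrable for every $c<1$.
\end{eg}

\end{document}
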